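# Partial regularity for the stochastic Landau–Lifshitz–Gilbert equation in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Landau–Lifshitz–Gilbert equation on the $d$-dimensional torus, driven by thermal noise and by transport noise of arbitrary size. For every $d\ge2$ and every initial map of finite energy, we construct a martingale solution that is Hölder continuous outside a closed set of finite $d$-dimensional parabolic Hausdorff measure. Almost surely, every time slice of this set has finite $(d-2)$-dimensional measure. The proof rests on the cancellation that odd-order noise produces in energy identities, and on a new elliptic inequality valid in all dimensions. For $d\ge5$ the result appears to be new even without noise.

## 1 Introduction

Let $w^1,w^2,\dots$ be independent Wiener processes and let $b\in\mathbb R$. The subject of this paper is the Stratonovich equation
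$$du=\big[-u\times(u\times\Delta u)+b\,u\times\Delta u\big]dt+\sum_{k}\big(\sigma_k\cdot\nabla u+u\times h_k\big)\circ dw^k_t \tag{1.1}$$
for a random map $u:[0,T]\times\mathbb T^d\to\mathbb S^2$. When $\sigma_k=0$, it is the stochastic Landau–Lifshitz–Gilbert equation of micromagnetics. When $b=0$, it is a stochastic harmonic map flow. The transport term represents a fluctuating current or velocity, and has the same parabolic scaling as the diffusion. Solutions can blow up, without noise [DW] and with it [H2], so the natural question concerns the size of the singular set.

Without noise, global weak solutions were constructed in [AS]. For $b=0$, Chen and Struwe [CS] found, in every dimension, solutions that are smooth outside a closed set of locally finite $d$-dimensional parabolic measure, and Cheng [C] estimated its time slices. Their arguments use a parabolic monotonicity formula that is not available for $b\neq0$. In that case, partially regular solutions were constructed by Melcher [Me] for $d=3$ and by C. Wang [W] for $d\le4$. Conditional results, for solutions assumed to be stationary in a suitable sense, are due to Moser [Mo] and Liu [L].

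Much less is known with noise. Brzeźniak, Goldys and Jegaraj [BGJ] constructed weak martingale solutions for $d=3$. Hocquet [H1] obtained partially regular solutions for $d=2$, $b=0$ and $\sigma_k=0$. For the Navier–Stokes equations, Flandoli and Romito [FR] bounded the singular set under additive noise. Agresti [A] recently bounded the set of singular *times* for semilinear equations with multiplicative noise. His theory requires an energy bound in a space of subcritical spatial regularity, and $H^1$ is supercritical for (1.1) when $d\ge3$.

To the best of my knowledge, partial regularity for (1.1) has remained open in every dimension $d\ge3$ when noise is present, and for $d\ge5$, $b\ne0$ even when it is absent. Theorem 2.2 covers both cases.

The stochastic part of the proof uses the main idea of Y. Wang and Du [WD]. In their Schauder theory for linear equations of order $2m$, they observed that leading noise of *odd* order disappears from the martingale part of the energy identity. Moments of every order then require no extra coercivity, whereas for even order they can be infinite. Following [DL], they derived Hölder estimates from local energy estimates alone, by freezing coefficients on dyadic cylinders.

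This suits (1.1) for two reasons. First, the energy of (1.1) does not control $\nabla^2u$, so a martingale term containing second derivatives could not be estimated. Second, a bound on the singular set needs local estimates on all small cylinders at once, so their failure probabilities must decay faster than any power of the radius. The cancellation supplies both.

The deterministic part concerns the Ginzburg–Landau quantities
$$e_\varepsilon(v)=\tfrac12|\nabla v|^2+\frac{(1-|v|^2)^2}{4\varepsilon^2},\qquad H_\varepsilon(v)=\Delta v+\frac{1-|v|^2}{\varepsilon^2}\,v .$$
The restriction $d\le4$ in earlier work arises because $H_\varepsilon\in L^2$ is too weak, in higher dimensions, to give a monotonicity formula at every point of a time slice. The following lemma removes it. Here $(v)_B$ denotes the mean of $v$ over $B$.

**Lemma 1.1.** *Let $d\ge2$ and $\delta>0$. There are $\eta,C>0$, depending only on $d$ and $\delta$, with the following property. If $\varepsilon\le\eta$, $v\in H^2(B_1;\mathbb R^3)$, $|v|\le1$ and $\int_{B_1}e_\varepsilon(v)\le\eta$, then*
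$$\int_{B_{1/2}}e_\varepsilon(v)\le\delta\int_{B_1}\big(e_\varepsilon(v)+|H_\varepsilon(v)|^2\big)+C\int_{B_1}|v-(v)_{B_1}|^2 .$$

Its proof uses monotonicity only on a set carrying most of the energy. This way of selecting points comes from varifold theory [Al, B]. It is combined with a variant of Lipschitz truncation [AF] and with the Hardy space method of Evans [E], whose parabolic versions are in [F, CLL]. The strategy of working on time slices is that of [Mo, Me, W].

Section 2 states the main theorem. Section 3 contains the stochastic estimates for a penalised equation, and Section 4 turns them into decay of the local energy. Section 5 completes the proof of the theorem, and Section 6 proves Lemma 1.1.

## 2 Notation and main results

Functions on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ are identified with periodic functions, and repeated indices $i,j$ are summed. We write $B_r(x)$ for open balls, $B_r=B_r(0)$ and $Q_r=(-r^2,r^2)\times B_r$. The parabolic metric is $\max\{|x-y|,|t-s|^{1/2}\}$. Its closed balls are denoted by $P_r(z)$ and its $d$-dimensional Hausdorff measure by $\mathcal P^d$.

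**Assumption.** Throughout, $d\ge2$ and $u_0\in H^1(\mathbb T^d;\mathbb S^2)$. The fields $\sigma_k:\mathbb T^d\to\mathbb R^d$ and $h_k:\mathbb T^d\to\mathbb R^3$ are nonrandom, and
$$K_k:=\|\sigma_k\|_{C^2}+\|h_k\|_{C^2}\quad\text{satisfies}\quad\sum_kK_k^2\le K^2<\infty.$$

Unless stated otherwise, constants $C,c>0$ depend only on $d,b,K,T$ and $\|\nabla u_0\|_{L^2}$. Put
$$\Lambda_ku=\sigma_k\cdot\nabla u+u\times h_k .$$

**Definition 2.1.** A *martingale solution* of (1.1) consists of a filtered probability space, Wiener processes $w^k$ on it, and an adapted process $u$ such that, almost surely:

1. $u\in C([0,T];L^2)\cap L^\infty(0,T;H^1)$, $|u|=1$ and $u(0)=u_0$;
2. $u\times\Delta u:=\partial_i(u\times\partial_iu)$ belongs to $L^2((0,T)\times\mathbb T^d)$;
3. in $H^{-1}$,
$$du=\Big[-u\times(u\times\Delta u)+b\,u\times\Delta u+\tfrac12\sum_k\Lambda_k^2u\Big]dt+\sum_k\Lambda_ku\,dw^k .$$

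Consider the largest open subset of $(0,T)\times\mathbb T^d$ on which a path of $u$ is locally Hölder continuous of every order $\alpha<1$ in the parabolic metric. Its complement is the *singular set* $S$, and $S_t=\{x:(t,x)\in S\}$.

**Theorem 2.2.** *Equation (1.1) has a martingale solution for which, almost surely,*
$$\mathcal P^d(S)\le\mathcal E\qquad\text{and}\qquad\mathcal H^{d-2}(S_t)\le\mathcal E\quad\text{for every }t\in(0,T).$$
*Here $\mathcal E$ is a random variable with finite moments of all orders.*

In three dimensions, the singular set therefore has finite length at every time. The endpoint $\alpha=1$ cannot be reached in general, since constant $u_0$ and $h_k$ already give a Brownian rotation. As in [CS, Me, W], the theorem concerns a constructed solution. It makes no claim about arbitrary weak solutions, uniqueness or higher regularity.

## 3 Auxiliary estimates for the penalised equation

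For $\varepsilon\in(0,1]$, put $Z_\varepsilon(u)=H_\varepsilon(u)+b\,u\times H_\varepsilon(u)$ and consider
$$du=\Big[Z_\varepsilon(u)+\tfrac12\sum_k\Lambda_k^2u\Big]dt+\sum_k\Lambda_ku\,dw^k,\qquad u(0)=u_0. \tag{3.1}$$
We abbreviate $e_\varepsilon,H_\varepsilon,Z_\varepsilon$ to $e,H,Z$.

The first lemma is the form that the cancellation of [WD] takes here. For a density $\Psi(x,u,p)$, where $p=(p_1,\dots,p_d)$, write $\int\Psi$ for $\int\Psi(x,u,\nabla u)\,dx$, and define
$$\mathcal L_k\Psi=-(\operatorname{div}\sigma_k)\Psi-\sigma_k\cdot\Psi_x+\partial_i\sigma_k^j\,\Psi_{p_i}\cdot p_j+\Psi_u\cdot(u\times h_k)+\Psi_{p_i}\cdot(p_i\times h_k+u\times\partial_ih_k).$$

**Lemma 3.1.** *At a $C^2$ map $u$, the derivative of $\int\Psi$ in the direction $\Lambda_ku$ is $\int\mathcal L_k\Psi$. For a scalar function $\phi(x)$,*
$$\mathcal L_k(\phi\Psi)=\phi\,\mathcal L_k\Psi-(\sigma_k\cdot\nabla\phi)\Psi .$$
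*Moreover, uniformly in $\varepsilon$,*
$$|\mathcal L_ke|\le CK_k(e+|u|^2),\qquad|\mathcal L_k^2e|\le CK_k^2(e+|u|^2). \tag{3.2}$$

*Proof.* The terms containing $\nabla^2u$ are part of the total derivative $\sigma_k\cdot\nabla[\Psi(x,u,\nabla u)]$. Integrating it by parts gives the first claim. The second follows from the definition. The $u$-gradient of the potential is parallel to $u$, so
$$\mathcal L_ke=-(\operatorname{div}\sigma_k)e+\partial_i\sigma_k^j\,p_i\cdot p_j+p_i\cdot(u\times\partial_ih_k).$$
This is a multiple of the potential plus a quadratic form in $(u,p)$. A second application of $\mathcal L_k$ preserves that structure, which gives (3.2). ∎

Consequently, the contribution of the noise to Itô's formula for $\int\Psi$ is
$$\sum_k\Big(\int\mathcal L_k\Psi\Big)dw^k+\frac12\sum_k\Big(\int\mathcal L_k^2\Psi\Big)dt .$$
We use this for $u\in C_tH^1\cap L^2_tH^2$ and two kinds of densities. For weighted squares of $u$ and $\nabla u$, Itô's formula is that of [KR]. For functions of $u$ with bounded second derivatives, it follows by mollifying in $x$. In both cases the identities of Lemma 3.1 extend to $H^2$ by density.

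The following standard compactness argument is needed twice.

**Lemma 3.2.** *Let $u^n$ solve*
$$du^n=\Big[f^n+\tfrac12\sum_k\Lambda_k^2u^n\Big]dt+\sum_k\Lambda_ku^n\,dw^k,\qquad u^n(0)=u_0,$$
*or the projection of this problem onto Fourier modes of size at most $n$. Suppose that $f^n$ is a measurable function of $u^n$, and that all moments of $\|u^n\|_{L^\infty_tH^1}+\|f^n\|_{L^2_{t,x}}$ are bounded in $n$.*

*Then a subsequence has copies on one probability space such that $u^n\to u$ almost surely in $C_tL^2$, the Wiener processes converge almost surely, and $f^n\rightharpoonup f$ in $L^2_{\omega,t,x}$. The limit solves the same equation with drift $f$.*

*Proof.* The Burkholder–Davis–Gundy (BDG) inequality and Kolmogorov's criterion bound $u^n$ in $C^{1/3}_tH^{-1}$. Together with the $H^1$ bound, this gives tightness in $C_tL^2$. Apply Skorokhod's theorem to $u^n$ and the Wiener processes, and use the filtrations they generate.

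Test the equation with a trigonometric polynomial $\psi$. The integrands $(u^n,\Lambda_k^*\psi)$ converge in $C([0,T];\ell^2)$. Stochastic integrals converge in probability in $L^2(0,T)$ when their integrands and driving processes converge in this way [DGT, Lemma 2.1]. The remaining terms pass to the limit by weak convergence. ∎

**Proposition 3.3.** *Equation (3.1) has a martingale solution $u=u^\varepsilon\in C_tH^1\cap L^2_tH^2$ with $|u|\le1$. The random variable*
$$\mathcal E_\varepsilon=\sup_t\int e+\int_0^T\!\!\int|H|^2$$
*satisfies $\mathbb E\,\mathcal E_\varepsilon^p\le C_p$ for every $p\ge2$, uniformly in $\varepsilon$.*

*Proof.* Let $\pi(u)=u/\max\{1,|u|\}$, and first replace $Z$ by
$$\Delta u+\varepsilon^{-2}(1-|u|^2)_+u+b\,\pi(u)\times\Delta u .$$
The middle term is bounded, and the last is orthogonal to both $u$ and $\Delta u$. Apply Itô's formula to powers of the $H^1$ norm of the Galerkin approximations, using Lemma 3.1 with $\Psi=|u|^2+|p|^2$. For fixed $\varepsilon$, this bounds all moments of their $L^\infty_tH^1\cap L^2_tH^2$ norms.

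Lemma 3.2 then gives a solution of the modified equation, because $\pi(u^n)$ converges boundedly in measure and $\Delta u^n$ converges weakly. By [KR], it is continuous in $H^1$.

Let $\Phi\ge0$ be a radial convex $C^2$ function with bounded Hessian that vanishes exactly on the closed unit ball. The modified drift contributes a nonpositive term to $d\int\Phi(u)$. Also, $\mathcal L_k\Phi=-(\operatorname{div}\sigma_k)\Phi$ and $|\mathcal L_k^2\Phi|\le CK_k^2\Phi$. Gronwall's lemma gives $\mathbb E\int\Phi(u)=0$. Hence $|u|\le1$, and $u$ solves (3.1).

Since $H\cdot Z=|H|^2$, every smooth $\phi(x)$ satisfies
$$d\int\phi e=\Big[-\int\phi|H|^2-\int\partial_i\phi\,\partial_iu\cdot Z+\frac12\sum_k\int\mathcal L_k^2(\phi e)\Big]dt+\sum_k\Big(\int\mathcal L_k(\phi e)\Big)dw^k. \tag{3.3}$$
Take $\phi=1$ and put $E_t=1+\int e$. By (3.2),
$$dE+\|H\|_{L^2}^2\,dt\le CE\,dt+dM,\qquad d\langle M\rangle\le CE^2dt .$$
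The second-order term in Itô's formula for $E^p$ is thus at most $C_pE^p\,dt$, and needs no help from the dissipation. Since $E_0$ does not depend on $\varepsilon$, the Gronwall and BDG inequalities give the stated bound. ∎

We next freeze the transport coefficient. The centred Gaussian field
$$Y_t(x)=\sum_k\sigma_k(x)w^k_t$$
satisfies $\mathbb E|Y_t(x)-Y_s(y)|^2\le C(|t-s|+|x-y|^2)$. It therefore has a version that is Hölder continuous of every order below $1/2$. By Fernique's theorem, its $C^{1/3}$ seminorm $\Xi$ has Gaussian tails.

For $z=(t_0,x_0)$, define the path, moving cylinder and rescaled map
$$\xi^z_t=x_0-Y_t(x_0)+Y_{t_0}(x_0),\qquad\mathcal Q_r(z)=\{(t,x):|t-t_0|<r^2,\ |x-\xi^z_t|<r\},$$
$$u_{r,z}(s,y)=u\big(t_0+r^2s,\ \xi^z_{t_0+r^2s}+ry\big).$$
For a map $v$ with a given penalisation parameter, put
$$\Theta_v(s)=s^{-d}\iint_{Q_s}e,\qquad X_v(s)=s^{2-d}\Big(\sup_{|t|<s^2}\int_{B_s}e+\iint_{Q_s}|H|^2\Big),$$
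$$\mathcal R_v=\sup_{|t|\le1}\Big\|v(t)-v(-1)-\int_{-1}^tZ(v)\Big\|_{H^{-1}(B_1)} .$$
For $v=u_{r,z}$, with parameter $\varepsilon/r$, denote $\Theta_v(1),X_v(1),\mathcal R_v$ by $\Theta(r,z),X(r,z),\mathcal R(r,z)$. Scaling gives
$$X_v(s)=X(sr,z),\qquad\Theta_v(s)=\Theta(sr,z),\qquad\Theta(r,z)=r^{-d}\iint_{\mathcal Q_r(z)}e .$$
We will also use that $X_v(s)\le(s'/s)^{d-2}X_v(s')$ for $s\le s'$.

**Lemma 3.4.** *Let $M$ be a continuous local martingale in a Hilbert space, with $M_0=0$. For integers $n,L\ge1$,*
$$\mathbb P\Big(\sup_t\|M_t\|>2n\big(\langle M\rangle_T^{1/2}+2^{-Ln}\big),\ \langle M\rangle_T\le4^{Ln}\Big)\le2(2Ln+1)e^{-n^2/2}.$$

*Proof.* As in [P], Itô's formula shows that $\cosh(a\|M\|)\,e^{-a^2\langle M\rangle/2}$ is a supermartingale for each $a>0$. Hence
$$\mathbb P\big(\sup_t\|M_t\|>n2^j,\ \langle M\rangle_T\le4^j\big)\le2e^{-n^2/2}.$$
The event in the statement is contained in the union of these events over $|j|\le Ln$. ∎

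**Proposition 3.5.** *There are a constant $C_0\ge1$ and integer random variables $N_\varepsilon$, with $\mathbb P(N_\varepsilon>n)\le C2^{-n}$, such that the following holds almost surely. For all $n\ge N_\varepsilon$, $r=2^{-n}$, and all $z$ with $4r^2<t_0<T-4r^2$,*
$$X(r,z)\le C_0\big(\Theta(2r,z)+r^2\big), \tag{3.4}$$
$$\mathcal R(r,z)\le r^{1/2}X(2r,z)^{1/2}+C_0\,nr. \tag{3.5}$$

*Proof.* The path $\xi^z$ is not adapted, so we first work with a finite family of adapted paths. Let $(t_*,x_*,y_*)$ range over the grid of mesh $r^6$ in $[0,T]\times\mathbb T^d\times\mathbb T^d$. Set
$$\xi_t=y_*-Y_t(x_*),\qquad c_k=\sigma_k(x_*),\qquad\rho_k=\sigma_k-c_k .$$
Fix a smooth $\zeta_0$ with values in $[0,1]$, equal to $1$ on $(-2,2)\times B_{5/4}$ and supported in $(-3,3)\times B_{3/2}$. Put
$$\zeta(t,x)=\zeta_0\Big(\frac{t-t_*}{r^2},\frac{x-\xi_t}{r}\Big),\qquad\phi=\zeta^2 .$$

Apply the Itô–Wentzell formula [K2] to (3.3). With $\partial_t\phi$ denoting the derivative through the first argument of $\zeta_0$, we obtain
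$$d\int\phi e=\int\Big[e\,\partial_t\phi-\phi|H|^2-\partial_i\phi\,\partial_iu\cdot Z+\frac12\sum_kD_k\Big]dx\,dt+dM^1, \tag{3.6}$$
where
$$dM^1=\sum_k\int\big[\phi\,\mathcal L_ke-(\rho_k\cdot\nabla\phi)e\big]dx\,dw^k,$$
$$D_k=\phi\,\mathcal L_k^2e-2(\rho_k\cdot\nabla\phi)\mathcal L_ke+\big[\rho_k^i\rho_k^j\partial_{ij}\phi+(\sigma_k\cdot\nabla\sigma_k)\cdot\nabla\phi\big]e .$$

Put $R_ku=\rho_k\cdot\nabla u+u\times h_k$. The same formula gives
$$d\big[u(t,\xi_t+\cdot)\big]=\Big[(Z+\operatorname{div}G^1+G^0)\,dt+\sum_kR_ku\,dw^k\Big](t,\xi_t+\cdot), \tag{3.7}$$
where $G^1=\frac12\sum_k\rho_k\otimes R_ku$ and
$$G^0=\frac12\sum_k\big[R_ku\times h_k-(\operatorname{div}\sigma_k)R_ku-(c_k\cdot\nabla\sigma_k)\cdot\nabla u-u\times(c_k\cdot\nabla h_k)\big].$$
Define the $L^2(B_{3/2})$-valued martingale
$$M^2_t=\sum_k\int_0^t\mathbf 1_{\{|s-t_*|<3r^2\}}(R_ku)(s,\xi_s+r\,\cdot)\,dw^k_s .$$

Call $n$ *bad* if $\Xi>n$, or $\mathcal E_\varepsilon>2^n$, or the event of Lemma 3.4 with $L=d+2$ occurs for $M^1$ or $M^2$ at some grid point. There are at most $C2^{6(2d+1)n}$ grid points, so $n$ is bad with probability at most $C2^{-n}$. Let $N_\varepsilon$ be the least integer exceeding all bad $n$ and a sufficiently large constant.

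Now fix $n\ge N_\varepsilon$ and $z$. Choose the grid point nearest to $(t_0,\,x_0,\,x_0+Y_{t_0}(x_0))$. Since $\Xi\le n$,
$$\sup_t|\xi_t-\xi^z_t|\le Cnr^2,\qquad\lambda:=r+\sup_{\mathcal Q_{2r}(z)}|\rho|_{\ell^2}\le Cnr^{2/3}. \tag{3.8}$$
In particular, $\zeta=1$ on $\mathcal Q_r(z)$, and $\zeta$ is supported in $\mathcal Q_{2r}(z)$.

*Proof of (3.4).* Put
$$U=\sup_t\int\phi(e+1),\qquad V=r^{-2}\iint_{\mathcal Q_{2r}(z)}(e+1).$$
By (3.6), (3.2) and Young's inequality,
$$U+\iint\phi|H|^2\le CV+C\sup_t|M^1_t| .$$
The $\ell^2$ norm of the integrand of $M^1$ is at most $C\lambda r^{-1}\int\zeta(e+1)$. The Cauchy–Schwarz inequality therefore gives $\langle M^1\rangle_T\le C\lambda^2UV$, which is at most $4^{Ln}$ because $\mathcal E_\varepsilon\le2^n$. As $n$ is not bad,
$$\sup_t|M^1_t|\le Cn\lambda(UV)^{1/2}+2nr^{d+2}.$$
Since $n\lambda$ is small and $V\ge cr^d$, we can absorb $U$. Thus $U+\iint\phi|H|^2\le CV$, which implies (3.4).

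*Proof of (3.5).* Write $X=X(2r,z)$. For $|t-t_*|<3r^2$,
$$\|(\nabla u)(t,\xi_t+r\,\cdot)\|_{L^2(B_{3/2})}\le Cr^{-1}X^{1/2}.$$
On $\mathcal Q_{2r}(z)$ we have
$$|R u|_{\ell^2}\le\lambda|\nabla u|+C,\qquad|G^1|\le C\lambda(|\nabla u|+1),\qquad|G^0|\le C(|\nabla u|+1).$$
After rescaling (3.7), the time integral of $\operatorname{div}G^1+G^0$ therefore has $H^{-1}(B_{3/2})$ norm at most $C\lambda(X^{1/2}+r)$. Moreover,
$$\langle M^2\rangle_T^{1/2}\le C(\lambda X^{1/2}+r)\le2^{Ln},$$
so $\sup_t\|M^2_t\|\le Cn(\lambda X^{1/2}+r)$.

It remains to replace $\xi$ by $\xi^z$. By (3.8), this translates the rescaled variable by at most $Cnr$. Translation by a vector $a$ changes a function $f$ by at most $|a|\|\nabla f\|_{L^2}$ in $L^2$, and by at most $|a|\|f\|_{L^2}$ in $H^{-1}$. Applying the first bound to the rescaled $u$ and the second to the rescaled $Z$ gives an additional error $CnrX^{1/2}$. Finally, $Cn\lambda\le r^{1/2}$ for large $n$. ∎

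## 4 Interior decay estimates

The next statement is deterministic. It compares a map of small energy with a solution of a model equation having constant coefficients.

**Theorem 4.1.** *For each $\alpha\in(0,1)$ there are $J\in\mathbb N$ and $\eta>0$ with the following property. Let $v\in C_tH^1\cap L^2_tH^2$ be defined on $Q_2$, with $|v|\le1$ and penalisation parameter at most $\eta$. Suppose that, for some $A\in(0,\eta]$,*
$$X_v(2)\le A,\qquad\mathcal R_v\le\eta A^{1/2},$$
$$X_v(s)\le C_0\Theta_v(2s)+\eta A\quad\text{for }s=1,2^{-1},\dots,2^{-2J}.$$
*Then $X_v(2\theta)\le\theta^{2\alpha}A$, where $\theta=4^{-J}$.*

*Proof.* We will find a constant $C_1$ independent of $J$, and we fix $J$ so that $C_116^{-J}<16^{-\alpha J}$. Suppose the assertion fails for every $\eta$. Take counterexamples $v_n,\varepsilon_n,A_n$ with $\eta=1/n$, and put
$$m_n=(v_n(-1))_{B_1},\qquad q_n=A_n^{-1/2}(v_n-m_n).$$

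The gradients $\nabla q_n$ are bounded in $L^\infty_tL^2$, and $A_n^{-1/2}H(v_n)$ is bounded in $L^2(Q_1)$. Uniformly in $|t|\le1$,
$$q_n(t)-q_n(-1)=\int_{-1}^tA_n^{-1/2}Z(v_n)+o(1)\quad\text{in }H^{-1}(B_1).$$
Thus $q_n$ is bounded in $L^\infty_tH^1(B_1)$ and asymptotically equicontinuous in $H^{-1}(B_1)$. Along a subsequence,
$$q_n\to q\ \text{ in }C([-1,1];L^2(B_1)),\qquad m_n\to m,\qquad A_n^{-1/2}H(v_n)\rightharpoonup G .$$
Also $v_n\to m$ boundedly in measure, so $\partial_tq=G+b\,m\times G$.

The identity $v_n\times H(v_n)=\partial_i(v_n\times\partial_iv_n)$ gives $m\times G=m\times\Delta q$. Furthermore,
$$A_n^{-1/2}\big\|1-|v_n|^2\big\|_{L^2(Q_1)}\le C\varepsilon_n\to0 .$$
This gives $|m|=1$ and, on taking gradients, $\nabla(m\cdot q)=0$.

Let $q^\perp$ be the component of $q$ orthogonal to $m$. Then $\nabla q=\nabla q^\perp$. Identifying $m\times$ with multiplication by $\sqrt{-1}$, we find the model equation
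$$\partial_tq^\perp=(1+\sqrt{-1}\,b)\Delta q^\perp\quad\text{in }Q_1 .$$
Its interior estimates give $|\nabla q|\le C$ on $Q_{1/2}$. Hence, for $s\le1/2$,
$$\lim_nA_n^{-1}\iint_{Q_s}|v_n-(v_n(t))_{B_s}|^2\le Cs^{d+4}. \tag{4.1}$$

Choose $\delta$ by $2^{d+1}C_0\delta=1/32$. For fixed $s\le1/2$ and large $n$, Lemma 1.1, rescaled to $B_s$, applies at almost every time, because $A_n\to0$ and $\varepsilon_n\to0$. Integration over $|t|<s^2$ gives
$$\Theta_{v_n}(s/2)\le2^{d+1}\delta\,X_{v_n}(s)+Cs^{-d-2}\iint_{Q_s}|v_n-(v_n(t))_{B_s}|^2 .$$
Let $x_j=\limsup_nA_n^{-1}X_{v_n}(2\cdot4^{-j})$. Combining the last inequality with (4.1) and the hypothesis on $X_{v_n}$, we obtain
$$x_1\le4^{d-2},\qquad x_{j+1}\le\tfrac1{32}x_j+C16^{-j}\quad(1\le j<J).$$
Therefore $x_J\le C_116^{-J}$, with $C_1$ independent of $J$. But the choice of counterexamples gives $x_J\ge16^{-\alpha J}$, a contradiction. ∎

**Corollary 4.2.** *For each $\alpha\in(0,1)$ there are constants $\eta_\alpha,r_\alpha,C_\alpha>0$ such that the following holds almost surely. If $R\le\min\{r_\alpha,2^{-N_\varepsilon}\}$ is dyadic, $R^2<t_0<T-R^2$ and $X(R,z)\le\eta_\alpha$, then*
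$$X(s,z)\le C_\alpha(s/R)^{2\alpha}\qquad\text{for }2\varepsilon/\eta_\alpha\le s\le R .$$

*Proof.* Let $\eta_\alpha=\eta$ and $\theta$ be as in Theorem 4.1. Choose $r_\alpha$ so that $r_\alpha^{2\alpha}\le\eta$ and, for all $r=2^{-n}\le r_\alpha$,
$$C_0r^{2-2\alpha}\le\eta,\qquad r^{1/2}+C_0nr^{1-\alpha}\le\eta .$$
Set $R_i=\theta^iR$ and $A_i=\theta^{2\alpha i}\eta$, so that $A_i\ge R_i^{2\alpha}$.

Suppose that $X(R_i,z)\le A_i$ and $R_i\ge2\varepsilon/\eta$. By (3.4) and (3.5), the map $u_{R_i/2,z}$ satisfies the hypotheses of Theorem 4.1 with $A=A_i$. Hence $X(R_{i+1},z)\le A_{i+1}$. Induction gives the estimate at the radii $R_i$, and intermediate radii cost only a constant. ∎

## 5 Existence and the size of the singular set

To pass from moving cylinders to fixed ones, we need a version of Krylov's square root law [K1]. Extend $Y$ constantly in time outside $[0,T]$, and put
$$\Gamma_n(t)=2^n\sup_{|s-t|\le4^{-n}}\|Y_s-Y_t\|_{L^\infty}.$$

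**Lemma 5.1.** *There is a constant $C_2$ such that, almost surely, $\liminf_n\Gamma_n(t)\le C_2$ for every $t\in[0,T]$.*

*Proof.* Fix $t$. Let $O_m$ be $2^m$ times the larger of the oscillations of $s\mapsto Y_s\in L^\infty$ on the two intervals where $4^{-m-1}\le|s-t|\le4^{-m}$. These variables are independent. Brownian scaling, Fernique's theorem and Jensen's inequality give $\mathbb Ee^{aO_m}\le e^{Ca}$ for $0\le a\le2$.

Since $\Gamma_n(t)\le\sum_{m\ge n}2^{n-m}O_m$, we have
$$\sum_{n=1}^N\Gamma_n(t)\le\sum_ma_mO_m,\qquad0\le a_m\le2,\qquad\sum_ma_m\le2N .$$
Thus $\mathbb E\exp\big(\sum_{n\le N}\Gamma_n(t)\big)\le e^{2CN}$.

By Chebyshev's inequality and the Borel–Cantelli lemma, there is a constant $C'$ such that, almost surely for large $N$, we have $\sum_{n\le N}\Gamma_n(t)\le C'N$ at all $t\in2^{-6N}\mathbb Z\cap[0,T]$. Moving $t$ to the nearest such point changes each $\Gamma_n(t)$, $n\le N$, by at most $2\Xi2^{-N}$. The averages of $\Gamma_n(t)$ are therefore eventually at most $C'+1$, for every $t$. ∎

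*Proof of Theorem 2.2.*

**Step 1. The solution.** Apply Lemma 3.2 to $u^\varepsilon$ along a sequence $\varepsilon\to0$, including the fields $Y^\varepsilon$ among the variables in Skorokhod's theorem. Almost surely, $u^\varepsilon\to u$ in $C_tL^2$ and $Y^\varepsilon\to Y$ uniformly. We may also assume that $H_\varepsilon(u^\varepsilon)\rightharpoonup G$ in $L^2_{\omega,t,x}$.

The energy bound gives $|u|=1$ and $u\in L^\infty_tH^1$. The limiting drift is $G+b\,u\times G$. Passing to the limit in $u^\varepsilon\times H_\varepsilon=\partial_i(u^\varepsilon\times\partial_iu^\varepsilon)$ gives $u\times G=u\times\Delta u$.

Since $|u|=1$, we have $u\cdot\Lambda_ku=0$. For smooth $\phi$, integration by parts then gives
$$\langle\Lambda_k^2u,\phi u\rangle=-\int\phi|\Lambda_ku|^2 .$$
Itô's formula for the constant process $\int\phi|u|^2$ thus yields $u\cdot G=0$. Hence $G=-u\times(u\times\Delta u)$, and $u$ is a martingale solution.

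**Step 2. Regular points.** Apply Proposition 3.5 on the new probability space. By Fatou's lemma,
$$\mathcal E_*=1+\liminf_\varepsilon(\mathcal E_\varepsilon+N_\varepsilon)$$
has finite moments of all orders.

The rest of the argument is pathwise. Fix an outcome in the set of full probability on which the preceding statements and Lemma 5.1 hold. Pass to a subsequence, depending on this outcome, along which $\mathcal E_\varepsilon+N_\varepsilon\le\mathcal E_*$ and
$$e_\varepsilon(u^\varepsilon)\,dx\,dt\rightharpoonup\mu .$$
For every interval $I$ we have $\mu(I\times\mathbb T^d)\le|I|\,\mathcal E_*$.

Call $z$ *$\alpha$-good* if there is a dyadic $R\le\min\{r_\alpha,2^{-\mathcal E_*}\}$ such that
$$4R^2<t_0<T-4R^2,\qquad\limsup_\varepsilon X^\varepsilon(2R,z)<2^{2-d}\eta_\alpha .$$
Since $Y^\varepsilon$ converges uniformly to a continuous field, such a point has a neighbourhood $V$ with
$$\mathcal Q^\varepsilon_R(z')\subset\mathcal Q^\varepsilon_{2R}(z)\qquad\text{for all }z'\in V\text{ and all small }\varepsilon .$$
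Then $X^\varepsilon(R,z')\le\eta_\alpha$, and Corollary 4.2 gives
$$\limsup_\varepsilon X^\varepsilon(s,z')\le C_\alpha(s/R)^{2\alpha}\qquad(z'\in V,\ 0<s\le R). \tag{5.1}$$
In particular, every point of $V$ is $\alpha'$-good for every $\alpha'\in(0,1)$. The set $\mathcal G$ of good points is therefore open and independent of $\alpha$.

In the rest of this step, constants may depend on $\alpha$, $V$ and the outcome. For each $t$, we have $u^\varepsilon(t)\rightharpoonup u(t)$ in $H^1$. Thus (5.1) implies
$$\int_{B_s(x)}|\nabla u(t)|^2\le Cs^{d-2+2\alpha}\qquad\text{for }(t,x)\in V .$$
By Morrey's Dirichlet growth theorem, $u$ is locally $C^\alpha$ in $x$ on $V$, uniformly in $t$.

For regularity in time, test the remainder in (3.5) with a fixed $\psi\in C_c^\infty(B_1)$ of integral one. Use (5.1), let $\varepsilon\to0$, and apply the spatial estimate. Locally in $V$ this gives
$$\big|u(t',\xi^{(t,x)}_{t'})-u(t,x)\big|\le Cr^\alpha\qquad\text{for }|t'-t|\le r^2 .$$
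Since $|\xi^{(t,x)}_{t'}-x|\le C|t'-t|^{\alpha/2}$, it follows that
$$|u(t',x)-u(t,x)|\le C|t'-t|^{\alpha^2/2}.$$
As $\alpha<1$ is arbitrary, $S$ is disjoint from $\mathcal G$.

**Step 3. Covering the singular set.** Let $z=(t_0,x_0)\in S$. This point is not $\frac12$-good. By (3.4),
$$\limsup_\varepsilon\iint_{\mathcal Q_r^\varepsilon(z)}e_\varepsilon\ge c\,r^d$$
for all dyadic $r$ below a threshold that does not depend on $x_0$.

Lemma 5.1 provides arbitrarily small $r=2^{-n}$, depending only on $t_0$, with $\Gamma_n(t_0)\le C_2+1$. For these radii and small $\varepsilon$, the cylinder $\mathcal Q_r^\varepsilon(z)$ lies in the closed set $P_s(z)$, where $s=(C_2+3)r$. Hence
$$\mu(P_s(t_0,x_0))\ge c\,s^d\qquad\text{for every }x_0\in S_{t_0}, \tag{5.2}$$
along a sequence $s\to0$ depending only on $t_0$. Vitali's covering lemma now gives
$$\mathcal P^d(S)\le C\mu([0,T]\times\mathbb T^d)\le C\mathcal E_* .$$

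For the time slice, fix $s$ as in (5.2) and choose a maximal disjoint family $P_s(t_0,x_i)$ with $x_i\in S_{t_0}$. Its total $\mu$-mass is at most $2s^2\mathcal E_*$, so it has at most $C\mathcal E_*s^{2-d}$ members. The balls $B_{3s}(x_i)$ cover $S_{t_0}$. Letting $s\to0$ yields $\mathcal H^{d-2}(S_{t_0})\le C\mathcal E_*$.

The theorem follows with $\mathcal E=C\mathcal E_*$. ∎

## 6 Proof of Lemma 1.1

In this section $C$ depends only on $d$. Let $\mu=e\,dx$ on $B_1$, and put
$$E=\mu(B_1),\qquad D=\int_{B_1}(e+|H|^2),\qquad\bar v=(v)_{B_1},$$
$$a=1-|v|^2,\qquad j_i=v\times\partial_iv .$$
We may assume that $0<E\le1$ and $\varepsilon<1/8$. A number $L\ge1$ will be chosen first, and then $\eta$.

**Step 1. Monotonicity at most points.** Let $U$ be the open set of those $x\in B_{7/8}$ for which
$$\int_{B_s(x)}|H|^2>L^2\mu(B_s(x))\quad\text{for some }s<1/8 .$$
Besicovitch's covering theorem gives
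$$\mu(U)\le CL^{-2}D. \tag{6.1}$$

The tensor $T_{ij}=e\delta_{ij}-\partial_iv\cdot\partial_jv$ belongs to $W^{1,1}$ and satisfies
$$\partial_jT_{ij}=-H\cdot\partial_iv,\qquad\operatorname{tr}T\ge(d-2)e .$$
Testing this identity with $y-x$ on $B_s(x)$ gives, for almost every $s$,
$$\frac{d}{ds}\Big(s^{2-d}\mu(B_s(x))\Big)\ge-s^{2-d}\int_{B_s(x)}|H||\nabla v| .$$
If $x\in G:=B_{7/8}\setminus U$ and $s<1/8$, the right side is at least $-\sqrt2\,L\,s^{2-d}\mu(B_s(x))$. Gronwall's lemma therefore gives
$$\mu(B_s(x)\cap B_1)\le\gamma^2s^{d-2}\quad(x\in G,\ s>0),\qquad\gamma^2:=8^d\exp(L)\,E^{2/d}. \tag{6.2}$$
For $s\ge1/8$ this bound is immediate. We take $\eta$ so small that $\gamma\le1$.

**Step 2. The modulus and the potential.** Let $x\in G$ be a Lebesgue point of $v$, and write $v_s=(v)_{B_s(x)}$. Green's formula, the definition of $G$ and (6.2) give
$$\Big|\frac{dv_s}{ds}\Big|\le Cs\,(|\Delta v|)_{B_s(x)}\le Cs\varepsilon^{-2}+CL\gamma .$$
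By (6.2) and Poincaré's inequality,
$$1-|v_s|\le(a)_{B_s(x)}+(|v-v_s|)_{B_s(x)}\le C\gamma\varepsilon/s+C\gamma .$$
Integrating the first estimate up to $s=\gamma^{1/3}\varepsilon$ and using the second, we obtain
$$a\le\kappa:=CL\gamma^{2/3}\quad\text{almost everywhere on }G .$$
We take $\eta$ so small that $\kappa\le1/2$.

The function $a\ge0$ satisfies
$$-\tfrac12\Delta a+\varepsilon^{-2}a|v|^2=|\nabla v|^2+v\cdot H .$$
Fix $\zeta\in C_c^\infty(B_{3/4})$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_{1/2}$, and test this equation with $\zeta\min\{a,\kappa\}$. The two main terms on the left have nonnegative integrands. Since $\|a\|_{L^2}\le2\varepsilon E^{1/2}$, we get
$$\int_G\zeta\big(|\nabla a|^2+\varepsilon^{-2}a^2\big)\le C(\kappa+\varepsilon)D .$$
Now use the identity $|\nabla v|^2=|j|^2+\frac14|\nabla a|^2+a|\nabla v|^2$ on $G$. It follows that
$$\int_{B_{1/2}}e\le\mu(U)+C(\kappa+\varepsilon)D+\frac12\int\zeta|j|^2. \tag{6.3}$$

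**Step 3. A truncation with small mean oscillation.** Let $g=\chi(v-\bar v)$, where $\chi\in C_c^\infty(B_{13/16})$ takes values in $[0,1]$ and equals $1$ on $B_{3/4}$. Then $|g|\le2$ and $\|g\|_{H^1}^2\le CE$. Moreover,
$$\int_{B_s(x)}|\nabla g|^2\le C\gamma^2s^{d-2}\qquad(x\in\mathbb R^d\setminus U,\ s>0). \tag{6.4}$$
For $x\in G$, this follows from (6.2) and
$$\int_{B_s(x)\cap B_1}|v-\bar v|^2\le C\min\{s^d,E\}\le Cs^{d-2}E^{2/d}.$$
For $x\notin B_{7/8}$, the integral in (6.4) vanishes when $s<1/16$ and is always at most $CE$.

Let $\ell(x)=\operatorname{dist}(x,\mathbb R^d\setminus U)$, and define
$$\tau_y(x)=x+\tfrac12\ell(x)y,\qquad f=\frac1{|B_1|}\int_{B_1}g\circ\tau_y\,dy .$$
Each $\tau_y$, $y\in B_1$, is a bi-Lipschitz bijection of $\mathbb R^d$ with constants $1/2$ and $3/2$. It fixes the complement of $U$ pointwise, and so maps $U$ onto itself. Therefore $f\in H^1(\mathbb R^d)$, $|f|\le2$, $f=g$ outside $U$, and
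$$\|f\|_{L^2}\le C\|v-\bar v\|_{L^2},\qquad\int_U|\nabla f|^2\le C\int_U|\nabla g|^2\le C\mu(U)+C\|v-\bar v\|_{L^2}^2. \tag{6.5}$$

We claim that $f$ satisfies (6.4) on *every* ball $B_s(x)$. Let $x'$ be a nearest point to $x$ outside $U$.

If $\ell(x)\le2s$, then $\tau_y(B_s(x))\subset B_{5s}(x')$, and the claim follows from (6.4) at $x'$.

If $\ell(x)>2s$, then $\ell\ge s$ on $B_s(x)$. At almost every $x_1\in U$, applying (6.4) at a nearest point outside $U$ gives
$$|\nabla f(x_1)|\le\tfrac32\,(|\nabla g|)_{B_{\ell(x_1)/2}(x_1)}\le C\gamma/\ell(x_1).$$
Thus $|\nabla f|\le C\gamma/s$ on $B_s(x)$, and the claim holds in this case too.

Poincaré's inequality now gives
$$[f]_{\mathrm{BMO}}\le C\gamma. \tag{6.6}$$

**Step 4. The tangential part.** On the support of $\zeta$ we have $|j|^2=(j_i\times v)\cdot\partial_ig$. By (6.5), replacing $g$ with $f$ in $\int\zeta|j|^2$ causes an error of at most $C\mu(U)+C\|v-\bar v\|_{L^2}^2$.

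Since $\partial_ij_i=v\times H$, the function $F=\partial_i(\zeta j_i)$ satisfies $\|F\|_{L^2}\le CD^{1/2}$. Integration by parts gives
$$\int\zeta(j_i\times v)\cdot\partial_if=-\int f\cdot(F\times v)-\int f\cdot(\zeta j_i\times\partial_ig). \tag{6.7}$$
The first term on the right is bounded by $CD^{1/2}\|v-\bar v\|_{L^2}$.

For the second, take the Helmholtz decomposition $\zeta j_i=\beta_i+\partial_i\varphi$ on $\mathbb R^d$. Then
$$\partial_i\beta_i=0,\qquad\|\beta\|_{L^2}\le CE^{1/2},\qquad\|\nabla\varphi\|_{H^1}\le CD^{1/2}.$$
The div–curl theorem [CLMS], together with the duality between the Hardy space and BMO, states that
$$\Big|\int f\,\beta_i\,\partial_ig\Big|\le C[f]_{\mathrm{BMO}}\|\beta\|_{L^2}\|\nabla g\|_{L^2}$$
for bounded scalar $f$, divergence-free $\beta\in L^2$ and scalar $g\in H^1$. Apply this to components. By (6.6), the contribution of $\beta$ to (6.7) is at most $C\gamma D$.

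By the Hölder and Sobolev inequalities, the contribution of $\nabla\varphi$ is at most
$$C\|f\|_{L^{d+2}}\|\nabla\varphi\|_{L^{2+4/d}}\|\nabla g\|_{L^2}\le CE^{1/(d+2)}D .$$
Here we used $|f|\le2$ and $\|f\|_{L^2}^2\le CE$.

Inserting these bounds and (6.1) into (6.3), we arrive at
$$\int_{B_{1/2}}e\le C\big(L^{-2}+\kappa+\varepsilon+\gamma+E^{1/(d+2)}\big)D+CD^{1/2}\|v-\bar v\|_{L^2}+C\|v-\bar v\|_{L^2}^2 .$$
Choose $L$ so that $CL^{-2}\le\delta/3$. Then choose $\eta$ so that the other terms in parentheses contribute at most $\delta D/3$. Young's inequality, applied to the mixed term, completes the proof. ∎
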